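\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\mathcal L_a}
\newcommand{\dha}{\dot H^1_a}
\newcommand{\bd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\pa}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nonradial soliton resolution above the threshold]{Nonradial soliton resolution above the threshold for energy critical NLS with inverse square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy critical NLS on $\R^3$ with potential $a|x|^{-2}$, $-\frac14<a<0$, for data in the energy space with no symmetry or decay. We prove that a solution whose kinetic energy stays below $c(1+4a)^{-1/2}$ times that of the ground state splits, continuously in time and in the energy norm, into radiation and at most one modulated ground state. This multiple is arbitrarily large near the Hardy constant. For every $a$ we also classify the solutions that start near the ground state: they scatter, or split into one ground state and radiation, or reach twice the kinetic energy of the ground state. In particular, every solution trapped near the ground state manifold converges to it modulo radiation. The classification also holds for even solutions of the equation without potential. The proof rests on a third order Virial functional which controls $\pa_tu$, and on the spectral analysis of the nonradial modes.
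\end{abstract}
\maketitle

\section{Introduction}

Fix $a\in(-\frac14,0)$, and set $\la=-\Delta+\frac a{|x|^2}$ and $\nu=\sqrt{a+\frac14}$. This paper concerns the Cauchy problem
\begin{equation*}\tag{NLS$_a$}
(i\pa_t-\la)u+|u|^4u=0,\qquad u(0)=u_0\in\dot H^1(\R^3).
\end{equation*}
By Hardy's inequality, the kinetic energy $\|u\|_{\dha}^2=\langle\la u,u\rangle$ is comparable to $\|\nabla u\|_2^2$. A solution is a function in $C_t\dot H^1$ which satisfies the equation in $\dot H^{-1}$. Each $u_0$ generates a unique maximal solution (Proposition \ref{prop:lwp}), whose forward lifespan we denote by $[0,T^*)$. The energy
\[
E(u)=\tfrac12\|u\|_{\dha}^2-\tfrac16\|u\|_6^6
\]
is conserved. The ground state and its orbit under phase rotation and scaling are
\[
W(x)=(12\nu^2)^{\frac14}\Bigl(\frac{|x|^{2\nu-1}}{1+|x|^{4\nu}}\Bigr)^{\frac12},\qquad
W_{\theta,\lambda}(x)=e^{i\theta}\lambda^{-\frac12}W(x/\lambda).
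\]
We write $\bd(\phi)=\inf_{\theta,\lambda}\|\phi-W_{\theta,\lambda}\|_{\dha}$.

Killip, Miao, Visan, Zhang and Zheng \cite{KMVZZ} identified $E(W)$ as the natural threshold for scattering. Yang, Zeng and Zhang then described the threshold itself.

\begin{theorem}[\cite{YZZ}]
Let $a\in(-\frac14+\frac4{25},0)$. There are two radial solutions $W^-$ and $W^+$, with less and more kinetic energy than $W$, which converge exponentially to $W$ as $t\to\infty$. Let $E(u)=E(W)$. If $\|u_0\|_{\dha}<\|W\|_{\dha}$, if $u$ does not scatter forward, and if its forward orbit is precompact modulo scaling, then $u=W^-$ up to symmetries. If $\|u_0\|_{\dha}>\|W\|_{\dha}$ and $u_0\in H^1$ is radial, then $u$ blows up in both time directions.
\end{theorem}

For $a=0$ the theory below and at the threshold goes back to Kenig--Merle \cite{KM} and Duyckaerts--Merle \cite{DM}. The radial assumption on the lower branch was recently removed in \cite{SZ,CH,CW}, and the finite mass assumption on the upper branch in \cite{MMYZZ}.

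Above the threshold, the guiding question is the soliton resolution conjecture: a solution bounded in $\dot H^1$ should split into modulated solitons and radiation. For the energy critical wave equation this was proved for radial solutions in \cite{DKM2,JL}, for small nonradial blowup solutions in \cite{DKM1}, and along a sequence of times in \cite{DJKM}. Those proofs use finite speed of propagation. For the Schr\"odinger equation with $a=0$ and radial data, Nakanishi and Roy \cite{NR} showed that a finite mass solution slightly above the threshold scatters, blows up, or stays near the ground states. They left open what the last solutions do. The examples in \cite{OP,Sc,K3} show that their scale can degenerate in finite or infinite time.

Our goal is to prove resolution theorems for NLS$_a$ above the threshold, in the energy space and without symmetry. We say that $u$ \emph{resolves} if there are $u_+\in\dot H^1$ and functions $\theta(t)$, $\lambda(t)$ such that one of the following holds in $\dot H^1$ as $t\to T^*$:
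\begin{align*}
&\text{(R0)}\quad T^*=\infty,&&u(t)=e^{it\Delta}u_++o(1);\\
&\text{(R1)}\quad T^*=\infty,&&u(t)=W_{\theta(t),\lambda(t)}+e^{it\Delta}u_++o(1),&&\lambda(t)=o(\sqrt t);\\
&\text{(R2)}\quad T^*<\infty,&&u(t)=W_{\theta(t),\lambda(t)}+u_++o(1),&&\lambda(t)=o(\sqrt{T^*-t}).
\end{align*}

In our first result, the only hypothesis is a bound on the kinetic energy.

\begin{theorem}\label{thm:main1}
There is an absolute constant $c_0>0$ such that, for every $a\in(-\frac14,0)$, every solution of NLS$_a$ with
\[
\limsup_{t\to T^*}\|u(t)\|_{\dha}^2<\frac{c_0}\nu\,\|W\|_{\dha}^2
\]
resolves.
\end{theorem}

Thus, for any given $K$, soliton resolution holds up to $K$ times the kinetic energy of the ground state once $a$ is close enough to $-\frac14$. There is then enough energy for many bubbles, but at most one survives.

The next two results hold for every $a$. Let $\Pi$ denote the average over spheres centered at the origin, and note that $\nu^{-1}>2$.

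\begin{theorem}\label{thm:main2}
Let $a\in(-\frac14,0)$. There are $\delta,C>0$ such that every solution with
\[
\sup_{0\le t<T^*}\|u(t)\|_{\dha}^2\le\nu^{-1}\|W\|_{\dha}^2,\qquad \|u_0-\Pi u_0\|_{\dha}\le\delta
\]
resolves and obeys $\|u(t)-\Pi u(t)\|_{\dha}\le C\|u_0-\Pi u_0\|_{\dha}$ on $[0,T^*)$.
\end{theorem}

\begin{theorem}\label{thm:main3}
Let $a\in(-\frac14,0)$. For each small $\eps>0$ there is $\delta>0$ such that every $u_0\in\dot H^1(\R^3)$ with $\bd(u_0)<\delta$ falls into exactly one of the following cases.

a) The solution scatters as in {\rm(R0)}, and $\|u(t)\|_{\dha}\le\|W\|_{\dha}+\eps$ for all $t\ge0$.

b) The solution obeys $\bd(u(t))\le\eps$ on $[0,T^*)$, and {\rm(R1)} or {\rm(R2)} holds with $\|u_+\|_{\dha}\le\eps$.

c) At some time $t\in(0,T^*)$ we have $\|u(t)\|_{\dha}^2>2\|W\|_{\dha}^2$.

\noindent Cases a) and c) define open sets of data. Every $\phi$ close enough to $W$ has a real multiple in case b). If $u_0$ is in case b) and $u_0\in L^2$, then $\lambda(t)\to0$ as $t\to T^*$.
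\end{theorem}

\begin{remark}
1. A solution which stays $\delta$-close to the ground states is in case b). So the ground state manifold is conditionally asymptotically stable in the energy space. Taking $\phi\in C_c^\infty$, we also obtain smooth compactly supported data whose solutions concentrate a ground state in finite or infinite time.

2. Theorems \ref{thm:main2} and \ref{thm:main3} also hold for $a=0$ in the class of even functions, $u(t,-x)=u(t,x)$. The proofs below include this case.

3. We do not prove the conjecture for all bounded solutions, and we do not prove blowup in case c). The constant $c_0$ is small, so Theorem \ref{thm:main1} reaches above the threshold only for $a$ near $-\frac14$.
\end{remark}

We now describe the proof. In the variable $y=\log|x|$, the spherical average of $|x|^{1/2}u$ solves a one dimensional quintic NLS with a weight in front of the time derivative. The cubic NLS on the line has a conserved quantity of third order \cite{ZS}. In Section 5 we show that its quintic analogue is monotone for our equation, as long as the amplitude stays below an explicit constant, and that its derivative dominates $\|\pa_tu\|_2^2$. Higher order Morawetz functionals have been used for the error around a soliton, for instance in \cite{RS}. Ours is applied to the solution itself. We regularize it so that it is bounded on the energy space and still vanishes on stationary solutions. The outcome is a substitute for the dissipation identity of a heat flow.

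The nonradial part of $u$ solves a linear equation with a large time dependent potential, up to small errors. In Section 3 we exclude embedded eigenvalues for the nonradial modes around $W$. The sign argument used there is of the kind found in \cite{CGP}; see \cite{K2} for the equation without potential. In Section 4 we deduce a global smoothing estimate around any radial background of finite dissipation. No modulation parameters are needed. The commutator is a bounded function of the dilation generator, as in \cite{So}, and the passage from stationary to almost stationary backgrounds is in the spirit of \cite{MST}. Section 6 closes the coupled estimates.

In Section 7 we show that a fixed Fourier multiplier in $y$, applied to $E'(\Pi u)$, scatters. After the radiation is subtracted, the solution is therefore a Palais--Smale family, and it decomposes into bubbles as in \cite{St}. The dissipation bound excludes a second bubble; compare \cite{KKO,K1} for other models. Section 8 proves a one-pass lemma, in the sense of Nakanishi and Schlag \cite{NS}, and Theorem \ref{thm:main3}. The local theory of \cite{KMVZZ} requires $a>-\frac14+\frac1{25}$, so the Appendix gives a proof for the whole range.

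\section{Preliminaries}

From now on $-\frac14<a\le0$. If $a=0$, all functions are even. Constants may depend on $a$ unless they are called absolute.

\textbf{Notations.} Let $f(z)=|z|^4z$. Its real linear derivative $f'(z)$ is symmetric for the pairing $(g,k)=\Re\int g\bar k$. We write
\[
x=e^y\omega,\qquad u(t,x)=|x|^{-\frac12}v(t,y,\omega),\qquad (y,\omega)\in\cC=\R\times\mathbb S^2,
\]
and give $\mathbb S^2$ total measure one. For functions on $\cC$, the symbols $\nabla$, $\Delta$, $L^q$, $H^s$ refer to $\cC$, and $\pa=\pa_y$. Then NLS$_a$ becomes
\begin{equation}\label{cyl}
ie^{2y}v_t+Z(v)=0,\qquad Z(v)=(\Delta-\nu^2)v+f(v).
\end{equation}
With $\|v\|_\nu^2=\|\nabla v\|_2^2+\nu^2\|v\|_2^2$, we have
\[
\|u\|_{\dha}^2=4\pi\|v\|_\nu^2,\qquad \|u\|_6^6=4\pi\|v\|_6^6,\qquad \|u\|_2^2=4\pi\|e^yv\|_2^2.
\]
Scaling acts by $v\mapsto v(e^{2y_0}t,y+y_0,\omega)$. It preserves the $L^2_tH^s$ norms of $e^{-y}v$, $e^{-y}Z(v)$ and $e^yv_t$.

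We split $v=p+h$ with $p=\Pi v$, and call a function \emph{mean-free} if $\Pi$ annihilates it. The ground state becomes
\[
Q(y)=(3\nu^2)^{\frac14}(\cosh2\nu y)^{-\frac12},\qquad \|Q\|_\nu^2=\|Q\|_6^6=\tfrac{3\sqrt3\pi}4\nu^2.
\]
Since $\|p\|_\infty^2\le\|p\|_2\|p'\|_2\le\frac1{2\nu}\|p\|_\nu^2$ and $\nu\le\frac12$, we get
\begin{equation}\label{amp}
\max\bigl(\|p\|_\infty^2,\|\nabla v\|_2^2\bigr)\le\tfrac{3\sqrt3\pi}8\,\nu\,\frac{\|u\|_{\dha}^2}{\|W\|_{\dha}^2},\qquad \tfrac{3\sqrt3\pi}8<2.1.
\end{equation}

Sobolev embedding, the trace theorem and interpolation give
\begin{equation}\label{emb}
H^1(\cC)\subset L^2\cap L^6\cap L^\infty_yL^4_\omega\cap L^{12}_yL^{24/5}_\omega.
\end{equation}
In particular, with an absolute constant,
\begin{equation}\label{prod}
\|f'(p)g\|_{H^1}\lsm\|p\|_\infty^3(\|p\|_\infty+\|p'\|_2)\|g\|_{H^1}.
\end{equation}
The same bound holds in $H^{-1}$ by duality, and with all norms restricted to a slab $\Sigma_n=\{|y-n|<1\}$.

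We write $m(\pa)$ for the multiplier with symbol $m(i\xi)$. If $m$ is holomorphic and of polynomial growth between the lines $\Re s=0$ and $\Re s=\pm1$, then
\[
e^{\mp y}m(\pa)k=m(\pa\pm1)(e^{\mp y}k)
\]
whenever $k$ and $e^{\mp y}k$ lie in Sobolev spaces of some order.

\textbf{Stationary solutions.} Let $\cS=\{0\}\cup\{e^{i\theta}Q(\cdot-y_0):\theta,y_0\in\R\}$. This is the set of solutions of $Z(p)=0$ in $H^1(\R)$. Indeed, $\Im(\bar pp')$ is constant, hence zero, so $p$ is real after a phase rotation, and the real equation is integrated explicitly. By dominated convergence,
\begin{equation}\label{split}
p_n\rightharpoonup p\text{ in }H^1(\R)\quad\Longrightarrow\quad Z(p_n)-Z(p)-Z(p_n-p)\to0\text{ in }L^2.
\end{equation}

\begin{lemma}\label{lem:PS}
Let $p_n$ be bounded in $H^1(\R)$ with $Z(p_n)\to0$ in $H^{-1}$. Along a subsequence there is an integer $k\ge0$ such that
\[
p_n=\sum_{j=1}^ke^{i\theta_j}Q(\cdot-y_{j,n})+o(1)\text{ in }H^1,\qquad |y_{j,n}-y_{l,n}|\to\infty\ \ (j\ne l).
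\]
In particular $\|p_n\|_\nu^2\to k\|Q\|_\nu^2$.
\end{lemma}

\begin{proof}
If $\|p_n\|_\infty\to0$, then $\|p_n\|_\nu^2=\|p_n\|_6^6+o(1)\to0$. Otherwise a subsequence of translates has a nonzero weak limit, which lies in $\cS$. Subtracting it preserves the hypotheses by \eqref{split}, and lowers $\|p_n\|_\nu^2$ by $\|Q\|_\nu^2+o(1)$. This can be repeated only finitely many times.
\end{proof}

\textbf{Variational property of $W$.} The function $W$ maximizes $\|\phi\|_6/\|\phi\|_{\dha}$; see \cite{KMVZZ}. Hence
\begin{equation}\label{coer}
E(W)=\tfrac13\|W\|_{\dha}^2,\qquad E(\phi)\ge\tfrac13\|\phi\|_{\dha}^2\quad\text{if }\|\phi\|_{\dha}\le\|W\|_{\dha}.
\end{equation}
Normalized maximizing sequences for $\|p\|_6/\|p\|_\nu$ on the line are precompact up to translations \cite{Li}. Therefore, for radial $\phi_n$,
\begin{equation}\label{var}
\|\phi_n\|_{\dha}\to\|W\|_{\dha},\quad E(\phi_n)\to E(W)\quad\Longrightarrow\quad\bd(\phi_n)\to0.
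\end{equation}

\textbf{Strichartz estimate.} Let $U(t)$ be the free group of $\R^3$ written on $\cC$, and let
\[
\|h\|_{X(J)}=\|e^{-y}h\|_{L^2(J;H^1\cap W^{1,6})}.
\]

\begin{lemma}\label{lem:str}
Let $w\in C(J;H^1)$ solve $ie^{2y}w_t+(\Delta-\frac14)w=F_1+F_2$, and let $t_0\in J$. With an absolute constant,
\[
\|w\|_{L^\infty H^1}\lsm\|w(t_0)\|_{H^1}+\|e^{-y}F_1\|_{L^2H^1}+\|e^{-y}F_2\|_{L^2W^{1,6/5}}.
\]
If the right side is finite, then $U(-t)w(t)$ converges in $H^1$ at the ends of $J$. If $w$ is mean-free, then $\|w\|_{X(J)}$ obeys the same bound.
\end{lemma}

\begin{proof}
The function $\phi=|x|^{-1/2}w$ solves the free equation with source $|x|^{-5/2}(F_1+F_2)\in L^2_{t,x}$. The origin is removable because $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1(\R^3)$. The gradient of the source lies in $L^2_t(|x|^{-1}L^2+L^{6/5})\subset L^2_tL^{6/5,2}$. The endpoint estimate in Lorentz spaces \cite{KT} bounds $\nabla\phi$ in $L^\infty_tL^2\cap L^2_tL^{6,2}$ and gives the convergence. Since $L^{6,2}\subset L^6\cap|x|L^2$, it controls $e^{-y}(\pa-\frac12)w$ and $e^{-y}\nabla_\omega w$ in $L^2_t(L^2\cap L^6)$. For mean-free $w$ we conclude by the Poincar\'e inequality on $\mathbb S^2$.
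\end{proof}

\section{Spectral analysis for the linearized operator on nonradial functions}

For $P\in\cS$ let $L_P=-\Delta+\nu^2-f'(P)$. After a phase rotation we may assume $P\ge0$. Then $L_P$ acts on real and imaginary parts by
\[
L_+=-\Delta+\nu^2-5P^4,\qquad L_-=-\Delta+\nu^2-P^4.
\]
The positive function $Q^3$ satisfies $(-\pa^2-5Q^4)Q^3=-9\nu^2Q^3$, so $-9\nu^2$ is the bottom of the spectrum of this operator. On spherical harmonics of degree $\ell$ it follows that $L_-\ge L_+\ge\ell(\ell+1)-2-8a$. Hence
\begin{equation}\label{gap}
(L_Ph,h)\ge c_a\|h\|_2^2\quad\text{for mean-free }h,
\end{equation}
with $c_a=-8a$ if $a<0$. If $a=0$, evenness removes $\ell=1$ and we may take $c_a=4$. This is the only reason for the assumption that $a<0$ or $u$ is even.

For $\tau\in\R$ and a pair $k=(k_1,k_2)$ of complex functions, put
\[
\mathcal P_\tau k=(L_+k_1+i\tau e^{2y}k_2,\ L_-k_2-i\tau e^{2y}k_1).
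\]

\begin{proposition}\label{prop:emb}
If $k$ is mean-free, $e^{-y}k\in H^2$ and $\mathcal P_\tau k=0$, then $k=0$.
\end{proposition}

\begin{proof}
We project on one spherical harmonic, so that $-\Delta+\nu^2=-\pa^2+\mu^2$ with $\mu>1$. We use Levinson's theorem \cite[Chapter 3]{CL}: if a constant matrix $A$ has distinct eigenvalues $\lambda_j$ with eigenvectors $e_j$, and $B$ is integrable at infinity, then $Y'=(A+B(r))Y$ has a basis of solutions $e^{\lambda_jr}(e_j+o(1))$.

If $\tau=0$, solutions behave like $e^{\pm\mu y}$ at each end. As $\mu>1$, the function $k$ decays exponentially at both ends, and \eqref{gap} gives $k=0$.

Let $\tau\ne0$. The equation gives $e^yk\in L^2$. The pair $\alpha=k_1$, $\beta=-ik_2$ solves
\begin{equation}\label{ab}
L_+\alpha=\tau e^{2y}\beta,\qquad L_-\beta=\tau e^{2y}\alpha.
\end{equation}
We may assume that $\alpha,\beta$ are real and not both zero, and that $\tau>0$. With $r=e^y$, the functions $\psi_\pm=r^{1/2}(\alpha\pm\beta)$ lie in $L^2(dr)$ and satisfy
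\[
-\psi_\pm''\mp\tau\psi_\pm=O(r^{-2})\psi_++O(r^{-2})\psi_-.
\]
By Levinson's theorem, square integrability forces $(\psi_+,\psi_-)=ce^{-\sqrt\tau r}((0,1)+o(1))$ with $c\ne0$, and the derivatives decay at the same rate. Changing the sign if needed, we have $\alpha>0>\beta$ on a maximal interval $(y_0,\infty)$. By \eqref{ab}, both $\alpha L_+\alpha$ and $\beta L_-\beta$ are negative there. Either $y_0=-\infty$, where both functions decay, or one of $\alpha,\beta$ vanishes at $y_0$. Integration by parts over $(y_0,\infty)$ then contradicts \eqref{gap}.
\end{proof}

We need a quantitative form of this fact. For $K\ge2$ define
\[
\|g\|_K=\|(1-K^{-2}\pa^2)^{-\frac12}(1-\Delta)g\|_2\ \ge\ \|g\|_{H^1}.
\]

\begin{lemma}\label{lem:quant}
For each $\eta>0$ there is $K\ge2$ such that, for all $P\in\cS$ and all mean-free $k$ with $e^{-y}k\in L^2(\R;H^1)$,
\[
\|k\|_{L^2_tH^1(\Sigma_0)}\le\eta\,\bigl\|\|e^{-y}k\|_K\bigr\|_{L^2_t}+K\|(ie^{2y}\pa_t-L_P)k\|_{L^2_tH^{-1}(|y|<K)}.
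\]
\end{lemma}

\begin{proof}
Assume $P\ge0$ and take the Fourier transform in time of $\Re k$ and $\Im k$. It suffices to prove, uniformly in $\tau$ and $P$,
\[
\|k\|_{H^1(\Sigma_0)}\le\eta\|e^{-y}k\|_K+K\|\mathcal P_\tau k\|_{H^{-1}(|y|<K)}.
\]
Suppose this fails for $K=n$ with some $k_n,\tau_n,P_n$, normalized by $\|k_n\|_{H^1(\Sigma_0)}=1$. Then $g_n=e^{-y}k_n$ obeys $\|g_n\|_n\le1/\eta$. The spectral projection of $g_n$ on $\{1-\Delta>R^2\}$ has squared $H^1$ norm at most $(R^{-2}+n^{-2})\eta^{-2}$. So along a subsequence $k_n\to k\ne0$ in $H^1_{loc}$, and $e^{-y}k\in H^2$ by lower semicontinuity. We may also assume $P_n\to P\in\cS$ locally uniformly.

We have $\mathcal P_{\tau_n}k_n\to0$ in $H^{-1}_{loc}$. If $\tau_n$ were unbounded, division by $\tau_n$ would give $k=0$. So we may assume $\tau_n\to\tau$. Then $\mathcal P_\tau k=0$, contrary to Proposition \ref{prop:emb}.
\end{proof}

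\section{Linear estimates around a background of finite dissipation}

In this section $J$ is a compact interval and $h$ is mean-free. We write $g=e^{-y}h$ and $G=e^{-y}F$.

\begin{lemma}\label{lem:comm}
If $h\in C(J;H^1)$ solves $ie^{2y}h_t+(\Delta-\nu^2)h=F$, then for all $K\ge2$, with an absolute constant,
\[
\int_J\|g\|_K^2\,dt\lsm K\|h\|_{L^\infty H^1}^2+\|G\|_{L^2H^1}^2.
\]
\end{lemma}

\begin{proof}
By mollification in time we may assume $h_t\in H^1$. Testing the equation with cutoffs of $h_t$ shows that $e^yh_t\in L^2$. Let $Y=(\Delta-\nu^2)h$ and $z=e^{-y}Y$. Then $e^yh_t=i(z-G)$, so $z\in L^2$.

The odd function $m(s)=\log\frac{K+s}{K-s}$ satisfies $|m(i\xi)|\le\pi$ and
\[
\Re m(1+i\xi)\gtrsim\frac K{K^2+\xi^2},\qquad |m(1+i\xi)|^2\lsm\frac{1+\xi^2}{K^2+\xi^2}.
\]
The operator $im(\pa)(\Delta-\nu^2)$ is symmetric, so
\[
\frac d{dt}\,\frac12(im(\pa)Y,h)=(m(\pa+1)z,z-G).
\]
With $\mathcal I=\int_J\|(K^2-\pa^2)^{-1/2}z\|_2^2\,dt$, this gives $K\mathcal I\lsm\|h\|_{L^\infty H^1}^2+\mathcal I^{1/2}\|G\|_{L^2H^1}$. Thus $K^2\mathcal I$ obeys the claimed bound.

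On harmonics of degree $\ell\ge1$, the inverse of $\Delta-\nu^2$ is holomorphic for $|\Re s|<\sqrt2$. Therefore $g=((\pa+1)^2-\ell(\ell+1)-\nu^2)^{-1}z$. The symbol being inverted has modulus at least $\xi^2+\ell(\ell+1)-1\ge\frac13(1+\xi^2+\ell(\ell+1))$. Hence $\int_J\|g\|_K^2\,dt\le9K^2\mathcal I$.
\end{proof}

For a radial function $p$ we define the scale invariant \emph{dissipation}
\[
D(p;J)=\int_J\bigl(\|e^{-y}Z(p)\|_{H^{-1}}^2+\|e^yp_t\|_{H^{-1}}^2\bigr)\,dt.
\]

\begin{lemma}\label{lem:quiet}
Given $A,R\ge1$ and $\eps>0$, there is $\eps_1>0$ with the following property. Let $p\in C(J;H^1(\R))$, $\|p\|_{L^\infty H^1}\le A$ and $D(p;J)\le\eps_1$. Let $y_0\in\R$, and let $I\subset J$ be an interval with $|I|\le Re^{2y_0}$. Then:

1) $|p(t,y)-p(t',y)|\le\eps$ for $t,t'\in I$ and $|y-y_0|\le R$.

2) If $|I|\ge e^{2y_0}$, there is $P\in\cS$ with $|p(t,y)-P(y)|\le\eps$ for the same $t$ and $y$.
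\end{lemma}

\begin{proof}
By scaling let $y_0=0$. We have $\|e^y(p(t)-p(t'))\|_{H^{-1}}\le(R\eps_1)^{1/2}$, and local interpolation with the $H^1$ bound gives 1). In case 2) there is $t\in I$ with $\|e^{-y}Z(p(t))\|_{H^{-1}}^2\le\eps_1$. Any sequence of such functions $p(t)$, with $\eps_1\to0$, has a subsequence converging locally uniformly to an element of $\cS$. Together with 1), this proves 2).
\end{proof}

\begin{proposition}\label{prop:lin}
Let $J=[t_1,t_2]$, $p\in C(J;H^1(\R))$, $\|p\|_{L^\infty H^1}\le A$ and $D(p;J)\le B$. Let $h\in C(J;H^1)$, with $g\in L^2H^1$, solve
\[
ie^{2y}h_t+(\Delta-\nu^2+f'(p))h=F.
\]
Then
\[
\|h\|_{L^\infty H^1}+\|g\|_{L^2H^1}\le C(a,A,B)\bigl(\|h(t_1)\|_{H^1}+\|G\|_{L^2H^1}\bigr).
\]
\end{proposition}

\begin{proof}
By subdividing $J$ we may assume $D(p;J)\le\eps_1$, where $\eps_1=\eps_1(a,A)$ is small. Implicit constants depend on $a$ and $A$ only.

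\emph{Step 1.} We show that on $J$, and likewise on each subinterval,
\begin{equation}\label{step1}
\|g\|_{L^2H^1}+\|e^yh_t\|_{L^2H^{-1}}\lsm\|h\|_{L^\infty H^1}+\|G\|_{L^2H^1}.
\end{equation}
By the equation it is enough to bound $g$. We will choose parameters in the order $\eta_0,\eta,K,\Lambda,\eps,\eps_1$, and apply Lemma \ref{lem:quiet} with $R=K+3\Lambda$.

For each $n\in\mathbb Z$, tile the time axis by intervals $I$ of length $\Lambda e^{2n}$, where $\Lambda\ge1$. Let $3I$ be the concentric triple of $I$. Call $(n,I)$ \emph{active} if $|p|\ge\eta_0$ somewhere in $(I\cap J)\times\Sigma_n$. Apply Lemma \ref{lem:comm} with source $F-f'(p)h$, and use \eqref{prod} on each slab. If $\eta_0=\eta_0(A)$ is small, the inactive pairs can be absorbed, and
\begin{equation}\label{active}
\int_J\|g\|_K^2\,dt\lsm K\|h\|_{L^\infty H^1}^2+\|G\|_{L^2H^1}^2+\sum_{(n,I)\text{ active}}\|g\|_{L^2(I\cap J;H^1(\Sigma_n))}^2.
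\end{equation}
The left side is finite, and the constant does not depend on $K$ or $\Lambda$.

Take $\eps\le\eta_0/2$. If $(n,I)$ is active and $t\in3I\cap J$, then $\|p(t)\|_{L^\infty(\Sigma_n)}\ge\eta_0/2$ by Lemma \ref{lem:quiet}. Since $\sum_n\|p(t)\|_{L^\infty(\Sigma_n)}^2\lsm1$, each $t\in J$ belongs to $3I$ for at most $m_0=m_0(A)$ active pairs. In particular, at most $2m_0$ active pairs have $3I\not\subset J$. Each of these contributes $O(\Lambda\|h\|_{L^\infty H^1}^2)$ to \eqref{active}.

Now let $3I\subset J$, and rescale so that $n=0$. Let $P\in\cS$ be given by Lemma \ref{lem:quiet} on $3I$. Choose a cutoff $\chi(t)$ supported in $3I$, equal to $1$ on $I$, with $|\chi'|\le2/\Lambda$. Then
\[
(ie^{2y}\pa_t-L_P)(\chi h)=\chi F+ie^{2y}\chi'h+\chi(f'(P)-f'(p))h.
\]
Given $\eta$, take $K$ from Lemma \ref{lem:quant}. Then take $\Lambda$ large and $\eps$ small in terms of $K$ and $\eta$. That lemma yields
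\[
\|g\|_{L^2(I;H^1(\Sigma_n))}^2\lsm\eta^2\int_{3I}\|g\|_K^2\,dt+C_K\int_{3I}\|G\|_{H^1}^2\,dt.
\]
We sum over the active pairs, which overlap at most $m_0$ times. If $\eta=\eta(a,A)$ is small, the first term is absorbed in \eqref{active}. This proves \eqref{step1}. Decreasing $\eps_1$ later does not change its constant.

\emph{Step 2.} Let $\cQ(t)=\|h\|_\nu^2-(f'(p)h,h)$. Then
\[
\cQ'=-2(G,e^yh_t)-(\pa_t[f'(p)]h,h).
\]
To justify this, mollify in time for the first part of $\cQ$, as in Lemma \ref{lem:comm}, and use difference quotients for the second. Since $\|\Pi(g_1g_2)\|_{H^1(\R)}\lsm\|g_1\|_{H^1}\|g_2\|_{H^1}$, we obtain
\begin{equation}\label{Qprime}
|\cQ'|\lsm\|G\|_{H^1}\|e^yh_t\|_{H^{-1}}+\|e^yp_t\|_{H^{-1}}\|g\|_{H^1}\|h\|_{H^1}.
\end{equation}

Take a partition $\sum\chi_n^2(y)=1$ with $\chi_n$ supported in $|y-nR'|\le R'$ and $|\chi_n'|\lsm1/R'$. Then $\cQ$ equals the sum of its values on the functions $\chi_nh$, up to $O(R'^{-2}\|h\|_2^2)$. If $e^{2nR'}\le|J|$, Lemma \ref{lem:quiet} shows that $p(t)$ is uniformly close to an element of $\cS$ on the support of $\chi_n$, so we can use \eqref{gap}. The other $\chi_n$ are supported in $y\ge y_*:=\frac12\log|J|-R'$. Fixing $R'$ large and then $\eps_1$ small, we get $\cQ\ge\frac{c_a}2\|h\|_2^2-C\|h\|_{L^2(y>y_*)}^2$. Also $\cQ\ge\|\nabla h\|_2^2-C\|h\|_2^2$. Hence
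\begin{equation}\label{Qcoer}
\|h(t)\|_{H^1}^2\le C\cQ(t)+C'\|h(t)\|_{L^2(y>y_*)}^2.
\end{equation}

Split $J$ into $n_0$ intervals of equal length. On one of them, with left endpoint $s$, let $\mathsf H=\|h\|_{L^\infty H^1}$ and $\mathsf G=\|G\|_{L^2H^1}$. Interpolation between $H^1$ and $H^{-1}$, together with \eqref{step1}, gives
\[
\|h(t)-h(s)\|_{L^2(y>y_*)}^2\lsm\mathsf H\,e^{-y_*}|t-s|^{\frac12}(\mathsf H+\mathsf G)\lsm n_0^{-\frac12}\mathsf H(\mathsf H+\mathsf G).
\]
Combining this with \eqref{step1}, \eqref{Qprime} and \eqref{Qcoer}, we find
\[
\mathsf H^2\lsm\|h(s)\|_{H^1}^2+\bigl((\eps_1^{\frac12}+n_0^{-\frac12})\mathsf H+\mathsf G\bigr)(\mathsf H+\mathsf G).
\]
For $\eps_1$ small and $n_0$ large, $\mathsf H\lsm\|h(s)\|_{H^1}+\mathsf G$. We iterate $n_0$ times and apply \eqref{step1}.
\end{proof}

\section{Global analysis: a third order Virial functional}

For $q\in H^3(\R)$ let $\rho=|q|^2$, $j=\Im(\bar qq')$ and
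\[
M(q)=\tfrac12(i(q'''-\nu^2q'),q)+\tfrac56(i\rho^2q',q).
\]
From the identity $(\rho^2q)'=5\rho^2q'-4i\rho jq$ we compute
\begin{equation}\label{dM}
dM(q)[k]=(i(q'''-\nu^2q'+5\rho^2q'),k)=\bigl(i(\pa Z(q)+4i\rho jq),k\bigr).
\end{equation}
Note that $j'=\Im(\bar qZ(q))$. Along a radial solution of \eqref{cyl} we would therefore have, formally,
\[
\frac d{dt}M=\int e^{-2y}\bigl(|Z|^2+4\rho jj'\bigr)\,dy,
\]
and the first term is $\frac1{4\pi}\|u_t\|_2^2$. The second term is controlled as follows.

\begin{lemma}\label{lem:j}
If $q\in H^3(\R)$, $e^{-y}Z(q)\in L^2$ and $\rho\le\frac83$, then
\[
\|e^{-y}j\|_2\lsm\|e^{-y}Z(q)\|_2,\qquad 4\int e^{-2y}\rho jj'\,dy\ge-\tfrac{16}{27}\|e^{-y}Z(q)\|_2^2.
\]
\end{lemma}

\begin{proof}
We have $j'^2\le\rho|Z|^2$ and $j(-\infty)=0$. Young's inequality gives the first bound, and integration by parts gives $\int e^{-2y}(jj'-j^2)=0$. Thus
\[
4\int e^{-2y}\rho jj'=\int e^{-2y}\bigl(4(\rho-2)jj'+8j^2\bigr)\ge-\int e^{-2y}\,\tfrac12\rho(\rho-2)^2|Z|^2.
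\]
Finally, $\frac12\rho(\rho-2)^2\le\frac{16}{27}$ on $[0,\frac83]$.
\end{proof}

The functional $M$ is not defined on $H^1$. For large $K$, set
\[
r(s)=(K^2-s^2)^{-1},\qquad \tilde p=p+r(\pa)Z(p)=r(\pa)\bigl((K^2-\nu^2)p+f(p)\bigr).
\]
The map $p\mapsto\tilde p$ takes $H^1$ to $H^3$ and fixes $\cS$. Define also the odd functions
\[
m_1(s)=\frac s{(1-s^2/K^2)^2},\qquad m_2(s)=-5K\int_0^{s/K}\frac{\sigma^2\,d\sigma}{(1-\sigma^2)^2},\qquad\beta(s)=\frac{m_2(s)}{s^2},
\]
and the functional
\[
\cM(p)=M(\tilde p)+\tfrac12\bigl(i\beta(\pa)Z(p),Z(p)\bigr).
\]
For $|\Re s|\le1$ we have $|m_2(s)|\lsm K$ and $|\beta(s)|\lsm K^{-1}(1+|s|^2/K^2)^{-1}$. So $\cM$ is a continuous polynomial on $H^1(\R)$. It is invariant under translations and phase rotations, and it vanishes on $\cS$.

\begin{proposition}[Virial estimate]\label{prop:vir}
Given $A$, there are $K$ and $C$ with the following property. Let $J=[t_1,t_2]$, and let $p\in C^{1/2}(J;H^1(\R))$, with $e^yp_t\in L^2L^2$, solve $ie^{2y}p_t+Z(p)=F$. If $\|p\|_{H^1}\le A$ and $\|p\|_\infty^2\le\frac52$ on $J$, then
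\[
D(p;J)\le C\bigl(|\cM(p(t_1))|+|\cM(p(t_2))|+\|e^{-y}F\|_{L^2H^1}^2\bigr).
\]
\end{proposition}

\begin{proof}
Write $Z=Z(p)$, $z=e^{-y}Z$ and $G=e^{-y}F$, so that $e^yp_t=i(z-G)$. Let $\zeta=\xi/K$ and
\[
\|k\|_\pm^2=\int(1+\zeta^2)^{\pm1}|\hat k(\xi)|^2\,d\xi.
\]
Implicit constants depend on $A$ but not on $K$. Since $\|k\|_\infty\lsm K^{1/2}\|k\|_+$, multiplication by an $H^1$ function is bounded for $\|\cdot\|_+$ uniformly in $K$. By duality the same holds for $\|\cdot\|_-$. We first apply the chain rule formally and justify it at the end.

\emph{Step 1. The first term of $\cM$.} We have $\|\tilde p\|_{H^1}\lsm1$ and $\|\tilde p-p\|_\infty\lsm K^{-1/2}$. So $|\tilde p|^2\le\frac83$ for large $K$. Direct computation gives
\[
Z(\tilde p)=(K^2-\nu^2)r(\pa)Z+f(\tilde p)-f(p),\qquad \tilde p_t=r(\pa)(K^2-\nu^2+f'(p))p_t.
\]
Let $\tilde z=e^{-y}Z(\tilde p)$. It follows that
\begin{align}
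\|e^{-y}(\tilde p-p)\|_{H^1}+\|\tilde z-K^2r(\pa+1)z\|_{H^1}&\lsm K^{-1}\|z\|_-,\label{e1}\\
\|e^y\tilde p_t-iK^2r(\pa-1)z\|_2&\lsm K^{-2}\|z\|_-+\|G\|_2.\notag
\end{align}
In particular $\|\tilde z\|_2\lsm\|z\|_-$, $\|\tilde z\|_{H^1}\lsm K\|z\|_-$ and $\|\tilde z-K^2r(\pa-1)z\|_2\lsm K^{-1}\|z\|_-$.

Let $b=4ie^{-y}\rho j\tilde p$, where $\rho$ and $j$ are formed from $\tilde p$. By Lemma \ref{lem:j}, $\|b\|_2\lsm\|z\|_-$ and $(b,\tilde z)\ge-\frac{16}{27}\|\tilde z\|_2^2$. Denote by $\mathcal R$ any quantity of size $O(K^{-1}\|z\|_-^2+K\|z\|_-\|G\|_{H^1})$. The adjoint of $r(\pa-1)$ is $r(\pa+1)$, so \eqref{dM} gives
\begin{align*}
\frac d{dt}M(\tilde p)&=\bigl(i((\pa+1)\tilde z+b),e^y\tilde p_t\bigr)=(m_1(\pa+1)z,z)+(b,\tilde z)+\mathcal R\\
&\ge(m_1(\pa+1)z,z)-\frac{16}{27}\int\frac{|\hat z|^2}{(1+\zeta^2)^2}\,d\xi+\mathcal R.
\end{align*}

\emph{Step 2. The second term of $\cM$.} We have $Z_t=(\pa^2-\nu^2+f'(p))p_t$ and $\|\beta(\pa+1)z\|_+\lsm K^{-1}\|z\|_-$. Therefore
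\[
\frac d{dt}\,\frac12(i\beta(\pa)Z,Z)=(m_2(\pa+1)z,z)+\mathcal R.
\]

\emph{Step 3. Positivity.} The function $m=m_1+m_2$ is imaginary on the imaginary axis. By Taylor's formula,
\[
\Re m(1+i\xi)=m'(i\xi)+O\Bigl(\frac{K^{-1}}{1+\zeta^2}\Bigr),\qquad
m'(i\xi)=\frac{1+5\zeta^2}{(1+\zeta^2)^2}-\frac{4\zeta^2}{(1+\zeta^2)^3}\ge\frac1{1+\zeta^2}.
\]
Hence $\frac d{dt}\cM(p)\ge\frac{11}{27}\|z\|_-^2+\mathcal R$. We fix $K$ so large that
\[
\frac d{dt}\cM(p)\ge\tfrac14\|z\|_-^2-CK^2\|G\|_{H^1}^2.
\]
Since $\|z\|_{H^{-1}}\le\|z\|_-$ and $e^yp_t=i(z-G)$, integration gives the proposition.

\emph{Step 4. The chain rule.} Replace $p_t$ in the identities above by any $k\in H^1$ with $e^yk\in L^2$. They show that $d\cM(p)[k]=(\Gamma,e^yk)$ with $\|\Gamma\|_2\le C_K\|z\|_2$. Thus $\Gamma\in L^2_tL^2$. As $\cM$ is a polynomial and $p\in C^{1/2}_tH^1$, the trapezoid rule gives
\[
\cM(p(t+\tau))-\cM(p(t))=\tfrac12\bigl(\Gamma(t+\tau)+\Gamma(t),\,e^y(p(t+\tau)-p(t))\bigr)+O(\tau^{3/2}).
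\]
After division by $\tau$, the right side converges to $(\Gamma,e^yp_t)$ in $L^1_t$.
\end{proof}

\section{Spacetime bounds}

Let $N=f(p+h)-f(p)-f'(p)h$. Equation \eqref{cyl} splits into
\begin{equation}\label{sys}
ie^{2y}p_t+Z(p)=-\Pi N,\qquad ie^{2y}h_t+(\Delta-\nu^2+f'(p))h=-(1-\Pi)N.
\end{equation}

\begin{lemma}\label{lem:N}
If $\|h\|_{H^1}\le1$, then
\[
\|e^{-y}N\|_{W^{1,6/5}}+\|e^{-y}\Pi N\|_{H^1}\le C\|h\|_{H^1}\|e^{-y}h\|_{H^1\cap W^{1,6}},
\]
where $C$ depends only on a bound for $\|p\|_\infty+\|p'\|_2$.
\end{lemma}

\begin{proof}
Let $g=e^{-y}h$ and $\gamma=|g|+|\nabla g|$. Every monomial in $N$ is at least quadratic in $h$, so
\[
e^{-y}(|N|+|\nabla N|)\lsm|h|\gamma+|h|^4\gamma+|p'|(|h|+|h|^3)|g|.
\]
We must bound this in $L^{6/5}$ and in $L^2_yL^1_\omega$, and we use \eqref{emb}. For the first term the two norms are at most $\|h\|_3\|\gamma\|_2$ and $\|h\|_{L^\infty_yL^2_\omega}\|\gamma\|_2$. For the second they are at most $\|h\|_6^4\|\gamma\|_6$ and $\|h\|_{L^{12}_yL^{24/5}_\omega}^4\|\gamma\|_6$. For the third, $p'\in L^2_yL^\infty_\omega$, and the norm of $(|h|+|h|^3)|g|$ in $L^3_yL^{6/5}_\omega\cap L^\infty_yL^1_\omega$ is $O(\|h\|_{H^1}\|g\|_{H^1})$.
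\end{proof}

\begin{proposition}\label{prop:bounds}
There are an absolute constant $c_0>0$ and constants $\delta,C>0$ depending on $a$ such that the following holds for every solution $u$ on $J=[t_1,t_2]$.

1) If $\|u\|_{\dha}^2\le c_0\nu^{-1}\|W\|_{\dha}^2$ on $J$, then $\|h\|_{X(J)}\le C\|h\|_{L^\infty H^1}$.

2) If $\|u\|_{\dha}^2\le\nu^{-1}\|W\|_{\dha}^2$ on $J$ and $\|h(t_1)\|_{H^1}\le\delta$, then $\|h\|_{L^\infty H^1}+\|h\|_{X(J)}\le C\|h(t_1)\|_{H^1}$.

\noindent In both cases $\|h\|_{L^\infty H^1}\le1$ and
\begin{equation}\label{Dbound}
D(p;J)\le C\bigl(|\cM(p(t_1))|+|\cM(p(t_2))|+\|h\|_{L^\infty H^1}^2\bigr).
\end{equation}
In particular $D(p;J)$ is bounded in terms of $a$.
\end{proposition}

\begin{proof}
By continuous dependence and lower semicontinuity, we may assume $u(t_1)\in C_c^\infty(\R^3\setminus\{0\})$, at the cost of an arbitrarily small increase of the constants in the hypotheses. By \eqref{amp}, $\|p\|_\infty^2\le\frac52$ and $\|p\|_{H^1}\le A(a)$. Proposition \ref{prop:lwp} provides the regularity required in Proposition \ref{prop:vir}. By Lemma \ref{lem:ell}, $\|h\|_X$ is finite on any subinterval where $\|h\|_{H^1}\le\delta_0$.

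Consider such an interval $[t_1,T]$, and let $\mathsf N=\|h\|_{L^\infty H^1}\|h\|_X$ there. Proposition \ref{prop:vir} and Lemma \ref{lem:N} give
\begin{equation}\label{DN}
D(p;[t_1,T])\lsm|\cM(p(t_1))|+|\cM(p(T))|+\mathsf N^2.
\end{equation}
Write $h=h_1+h_2$, where $h_1$ solves the free equation of Lemma \ref{lem:str} with source $-(1-\Pi)N$ and $h_1(t_1)=0$. Both pieces are mean-free. Then $\|h_1\|_{L^\infty H^1}+\|h_1\|_X\lsm\mathsf N$, and
\begin{equation}\label{h2}
ie^{2y}\pa_th_2+(\Delta-\nu^2+f'(p))h_2=F:=(a-f'(p))h_1,\qquad\|e^{-y}F\|_{L^2H^1}\lsm\mathsf N.
\end{equation}
Moreover, $h$ solves the free equation with source $(a-f'(p))h-(1-\Pi)N$. Lemma \ref{lem:str} gives
\begin{equation}\label{hX}
\|h\|_X\lsm\|h(t_1)\|_{H^1}+\|e^{-y}h_2\|_{L^2H^1}+\mathsf N.
\end{equation}

In case 1), \eqref{amp} and the Poincar\'e inequality give $\|p\|_\infty+\|p'\|_2+\|h\|_{H^1}\lsm c_0^{1/2}$ with an absolute constant. So we may take $T=t_2$, and the constants in \eqref{h2} and \eqref{hX} are absolute. Apply Lemma \ref{lem:comm} to \eqref{h2} with $K=2$, and absorb $f'(p)h_2$ by \eqref{prod}. We obtain $\|h\|_X\lsm\|h\|_{L^\infty H^1}+\mathsf N$ with an absolute constant. For small $c_0$ the term $\mathsf N$ is absorbed as well.

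In case 2), let $Y(T)=\|h\|_{L^\infty H^1}+\|h\|_X$ on $[t_1,T]$. As long as $Y(T)<\delta_0$, the function $Y$ is continuous and \eqref{DN} gives $D(p;[t_1,T])\le B(a)$. Proposition \ref{prop:lin} then applies to \eqref{h2}. With \eqref{hX} it gives $Y\lsm\|h(t_1)\|_{H^1}+Y^2$, and the claim follows by continuity.

In both cases \eqref{Dbound} now follows from \eqref{DN}.
\end{proof}

\section{Convergence to a ground state and radiation}

\subsection{Properties of solutions with finite dissipation}
The first lemma identifies the radiation.

\begin{lemma}\label{lem:rad}
Let $p\in C(J;H^1(\R))$ solve $ie^{2y}p_t+Z(p)=F$, with $\|p\|_{L^\infty H^1}\le A$. Put
\[
w=(\pa-\tfrac12)^{-1}(\pa+2)^{-1}Z(p).
\]
Then $\|w\|_{H^1}\sim\|Z(p)\|_{H^{-1}}$, and $ie^{2y}w_t+(\pa^2-\frac14)w=\tilde F$ with
\[
\|e^{-y}\tilde F\|_{L^2H^1}\le C_A\bigl(D(p;J)^{\frac12}+\|e^{-y}F\|_{L^2H^1}\bigr).
\]
\end{lemma}

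\begin{proof}
Assume that the right side is finite, and let $z=e^{-y}Z(p)$, $G=e^{-y}F$. Difference quotients show that $\pa_tZ(p)=(\pa^2-\nu^2+f'(p))p_t$, and $e^y$ times this lies in $L^2H^{-3}$. The function $c(s)=(s-\frac12)^{-1}(s+2)^{-1}$ is holomorphic for $-1\le\Re s\le0$. The function $(s^2-\frac14)c(s)=\frac{s+1/2}{s+2}$ is holomorphic for $0\le\Re s\le1$. Since $e^yp_t=i(z-G)$,
\[
e^{-y}\tilde F=\Bigl[\frac{\pa+\frac32}{\pa+3}-c(\pa-1)(\pa-1)^2\Bigr]z+c(\pa-1)\bigl[(\pa-1)^2G+i(f'(p)-\nu^2)e^yp_t\bigr].
\]
Both symbols in the first bracket equal $1-\frac3{2s}+O(s^{-2})$ as $s\to\pm i\infty$. So this bracket maps $H^{-1}$ to $H^1$, as does $c(\pa-1)$. The bound follows from \eqref{prod}.
\end{proof}

The second lemma will exclude two bubbles.

\begin{lemma}\label{lem:one}
If $\|p\|_{H^1(\R)}\le A$, there is $P\in\cS$ such that
\[
|p(y)-P(y)|\le C(a,A)\,e^y\,\|e^{-y}Z(p)\|_{H^{-1}}\quad\text{for all }y\in\R.
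\]
\end{lemma}

\begin{proof}
Let $\kappa=\|e^{-y}Z(p)\|_{H^{-1}}<\infty$. Define $\tilde p$ as in Section 5 with a fixed $K$, and let $\tilde Z=Z(\tilde p)$. By \eqref{e1}, which does not use the amplitude bound, we have $|\tilde p-p|\lsm\kappa e^y$ and $\|e^{-y}\tilde Z\|_2\lsm\kappa$. As $\nu<1$,
\[
\int_{-\infty}^ye^{-\nu s}|\tilde Z(s)|\,ds\lsm\kappa e^{(1-\nu)y}.
\]
The operator $\pa^2-\nu^2+|\tilde p|^4$ has an integrable potential, so it has solutions asymptotic to $e^{\pm\nu y}$ at $-\infty$. Variation of constants and the boundedness of $\tilde p$ show that $e^{-\nu y}\tilde p$ has a limit at $-\infty$. Every complex number is the limit of $e^{-\nu y}P$ for some $P\in\cS$. For the corresponding $P$, the difference $k=\tilde p-P$ is $o(e^{\nu y})$ at $-\infty$. Hence
\[
k(y)=\int_{-\infty}^y\frac{\sinh\nu(y-s)}\nu\bigl(\tilde Z-f(\tilde p)+f(P)\bigr)(s)\,ds.
\]
Since $\||\tilde p|^4+|P|^4\|_1\lsm1$, Gr\"onwall's inequality for $e^{-\nu y}|k|$ gives $|k|\lsm\kappa e^y$.
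\end{proof}

\subsection{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}
The bound on $u-\Pi u$ in Theorem \ref{thm:main2} is part of Proposition \ref{prop:bounds}. Under the hypotheses of either theorem, that proposition gives an interval $J=[t_0,T^*)$ on which $v$ is bounded in $H^1$ and
\[
\|h\|_{L^\infty H^1}\le1,\qquad\|h\|_{X(J)}+D(p;J)<\infty.
\]
Let $w$ be as in Lemma \ref{lem:rad}. By \eqref{sys} and Lemmas \ref{lem:str}, \ref{lem:N} and \ref{lem:rad}, both $U(-t)h(t)$ and $U(-t)w(t)$ converge in $H^1$ as $t\to T^*$. So $h$ is part of the radiation, and it remains to decompose $p$.

\emph{Step 1. Removing the radiation.} We find a radial $\varphi(t)$ such that
\begin{equation}\label{PS}
Z(p(t)-\varphi(t))\to0\quad\text{in }H^{-1}\text{ as }t\to T^*.
\end{equation}
If $T^*=\infty$, let $\varphi(t)$ be the free solution with $w-\varphi\to0$ in $H^1$. By dispersion and Hardy's inequality on $\R^3$, $\varphi(t)\to0$ in $L^2(\R)$. Therefore, in $H^{-1}$,
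\[
Z(p)=(\pa^2+\tfrac32\pa-1)w=\pa^2\varphi+o(1),\qquad Z(p-\varphi)=Z(p)-\pa^2\varphi+o(1),
\]
which is \eqref{PS}. If $T^*<\infty$, then $e^yp_t\in L^1H^{-1}$, so $p(t)$ has a weak limit $\varphi$ in $H^1$. As $w(t)$ converges in $H^1$, the function $Z(p(t))$ converges in $H^{-1}$, necessarily to $Z(\varphi)$. Now \eqref{PS} follows from \eqref{split}.

By Lemma \ref{lem:PS}, the continuous function $\|p-\varphi\|_\nu^2/\|Q\|_\nu^2$ has only integer limit points. So it converges to an integer $k$. Every sequence $t_n\to T^*$ has a subsequence along which $p-\varphi$ decomposes into exactly $k$ bubbles.

\emph{Step 2. The scales.} Let $\tau(t)=t$ if $T^*=\infty$, and $\tau(t)=T^*-t$ otherwise. We claim that the center $y_n$ of any bubble at times $t_n$ satisfies
\begin{equation}\label{scale}
e^{2y_n}=o(\tau(t_n)).
\end{equation}
Take $\chi\in C_c^\infty(\R)$ with $\int Q\chi=1$. For $s<t$,
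\[
\Bigl|\int(p(t)-p(s))\chi(y-y_n)\,dy\Bigr|^2\lsm e^{-2y_n}(t-s)\,D(p;[s,T^*)).
\]
If $T^*<\infty$, put $s=t_n$ and let $t\to T^*$. The left side tends to $1$ as $n\to\infty$, which proves \eqref{scale}. If $T^*=\infty$, we may assume $y_n\to\infty$. Fix $s$ and put $t=t_n$. The left side again tends to $1$, so $\limsup e^{2y_n}/t_n\lsm D(p;[s,\infty))$. Then let $s\to\infty$.

\emph{Step 3. At most one bubble.} Since $D(p;J)<\infty$ and $\int^{T^*}dt/\tau(t)=\infty$, there is a sequence $t_n\to T^*$ with
\[
\tau(t_n)\|e^{-y}Z(p(t_n))\|_{H^{-1}}^2\to0.
\]
Suppose $k\ge2$, and let $y_{1,n}$, $y_{2,n}$ be two centers along a subsequence. We have $\varphi(t_n,y_{j,n})\to0$; when $T^*<\infty$, this is because $y_{j,n}\to-\infty$ by \eqref{scale}. Let $P_n\in\cS$ be given by Lemma \ref{lem:one} for $p(t_n)$. By \eqref{scale}, $|P_n(y_{j,n})|\to Q(0)$ for $j=1,2$. This is impossible, since $|y_{1,n}-y_{2,n}|\to\infty$.

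So $k\le1$. If $k=0$ and $T^*<\infty$, then $u(t)$ converges in $\dot H^1$, contrary to Proposition \ref{prop:lwp}. Hence $k=0$ gives (R0). If $k=1$, the distance from $p(t)-\varphi(t)$ to $\cS\setminus\{0\}$ tends to zero. Together with \eqref{scale}, this gives (R1) or (R2).\qed

\medskip
The bubble and the radiation decouple in $\dha$ and in $L^6$, because $e^{it\Delta}u_+\to0$ in $L^6\cap|x|L^2$ and because $\lambda(t)\to0$ in (R2). Therefore
\begin{equation}\label{energy}
\begin{aligned}
&\text{(R0):}&&\|u(t)\|_{\dha}^2\to2E(u);\\
&\text{(R1):}&&E(u)=E(W)+\tfrac12\|\nabla u_+\|_2^2;\\
&\text{(R2):}&&E(u)=E(W)+E(u_+),\qquad\|u(t)\|_{\dha}^2\to\|W\|_{\dha}^2+\|u_+\|_{\dha}^2.
\end{aligned}
\end{equation}

\section{Dynamics near the ground state}

\begin{lemma}[One pass]\label{lem:pass}
For each $\eps>0$ there is $\delta_1>0$ with the following property. If a solution obeys $\|u\|_{\dha}^2\le2\|W\|_{\dha}^2$ on $[t_1,t_2]$, and $\bd(u(t_j))\le\delta_1$ for $j=1,2$, then $\bd(u(t))\le\eps$ on $[t_1,t_2]$.
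\end{lemma}

\begin{proof}
Consider a sequence of such solutions and intervals, with distances at the endpoints tending to zero. Since $2\le\nu^{-1}$, Proposition \ref{prop:bounds} gives $\|h_n\|_{L^\infty H^1}+\|h_n\|_X\to0$. As $\cM$ vanishes on $\cS$, \eqref{Dbound} shows that the dissipation of $p_n$ tends to zero. Also $Z(p_n)\to0$ in $H^{-1}$ at the left endpoint. Lemmas \ref{lem:rad}, \ref{lem:N} and \ref{lem:str} now give $\sup_t\|Z(p_n(t))\|_{H^{-1}}\to0$.

By Lemma \ref{lem:PS}, $\|p_n(t)\|_\nu^2/\|Q\|_\nu^2$ is uniformly close to an integer. By continuity in $t$ this integer is $1$. The same lemma then gives $\sup_t\bd(u_n(t))\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $\eps<\frac1{20}\|W\|_{\dha}$, and take $\delta_1\le\eps$ from Lemma \ref{lem:pass}. The three cases exclude each other. We choose $\delta\ll\delta_1$, so that $E(u)$ is close to $E(W)$. Suppose that $\|u\|_{\dha}^2\le2\|W\|_{\dha}^2$ on $[0,t]$ and $\|u(t)\|_{\dha}=\|W\|_{\dha}$. Then $u(t)$ is nearly radial by Proposition \ref{prop:bounds}, so $\bd(u(t))\le\delta_1$ by \eqref{var}. Lemma \ref{lem:pass} gives
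\begin{equation}\label{back}
\bd(u(s))\le\eps\quad\text{for }0\le s\le t.
\end{equation}

\emph{The trichotomy.} Assume that c) fails. Then $u$ resolves by Theorem \ref{thm:main2}. In cases (R1) and (R2), \eqref{energy} and \eqref{coer} show that the squared $\dha$ norm of the radiation is at most $3(E(u)-E(W))$. This is less than $\delta_1^2/4$ for small $\delta$. So $\bd(u(t))\le\delta_1$ near $T^*$, and Lemma \ref{lem:pass} gives b).

In case (R0), \eqref{energy} gives $\|u(t)\|_{\dha}^2\le\frac34\|W\|_{\dha}^2$ for large $t$. If $\|u(s)\|_{\dha}>\|W\|_{\dha}$ at some time $s$, then equality holds at a later time. So $\|u(s)\|_{\dha}\le\|W\|_{\dha}+\eps$ by \eqref{back}. This is a).

\emph{Openness.} Case c) is open by continuous dependence. Let $u$ be in case a), and choose $T$ with $\|u(T)\|_{\dha}<\|W\|_{\dha}-2\eps$. A solution $\tilde u$ with nearby data obeys $\|\tilde u\|_{\dha}^2<2\|W\|_{\dha}^2$ on $[0,T]$ and $\|\tilde u(T)\|_{\dha}<\|W\|_{\dha}-\eps$. Thus $\bd(\tilde u(T))>\eps$. By \eqref{back}, the norm of $\tilde u$ never returns to $\|W\|_{\dha}$ after time $T$. So $\tilde u$ is in neither case b) nor case c).

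\emph{Occurrence of b).} Fix $c_-<1<c_+$ close to $1$. For $\phi$ close to $W$, the segment $\{c\phi:c_-\le c\le c_+\}$ lies in $\{\bd<\delta\}$. Moreover $E(c_\pm\phi)<E(W)$ and $\|c_-\phi\|_{\dha}<\|W\|_{\dha}<\|c_+\phi\|_{\dha}$. By \eqref{coer}, the corresponding solutions stay on their sides of the sphere of radius $\|W\|_{\dha}$. Case b) forces $E(u)\ge E(W)$. Hence $c_-\phi$ is in case a) and $c_+\phi$ is in case c). By connectedness, some $c\phi$ is in case b).

\emph{Finite mass.} Only (R1) needs an argument. If $u_0\in L^2$, then $u\in C_tH^1\cap C^1_tH^{-1}$ and the mass is conserved. On the ball $|x|<R\lambda(t)$, the $L^2$ norm of $u-W_{\theta,\lambda}$ is $o(\lambda(t))$ by H\"older's inequality. So $\limsup\lambda(t)\le\|u_0\|_2/\|W\|_{L^2(|x|<R)}$. Since $W\notin L^2(\R^3)$, we conclude by letting $R\to\infty$.
\end{proof}

\section{Appendix}

\begin{proposition}[Local theory]\label{prop:lwp}
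Let $-\frac14<a\le0$. Each $u_0\in\dot H^1$ generates a unique maximal solution, and its energy is conserved. If $T^*<\infty$, then $u(t)$ has no limit in $\dot H^1$ as $t\to T^*$. On each compact subinterval $J$ of the lifespan, $u$ depends continuously on $u_0$ in $C(J;\dot H^1)$. If $u_0\in C_c^\infty(\R^3\setminus\{0\})$, then $u_t\in L^\infty(J;L^2)$ and $u\in C^{1/2}(J;\dot H^1)$.
\end{proposition}

\begin{proof}
We work on $\R^3$. Let $B(\phi,r)$ be the closed ball in $\dha$, and fix a small $\eps=\eps(a)$. We use two facts. First, if $\phi_n\rightharpoonup\phi$ and $\phi_n\in B(\phi,2\eps)$, then the Brezis--Lieb lemma \cite{BL} and Sobolev embedding give
\begin{equation}\label{BL}
E(\phi_n)\ge E(\phi)+\tfrac14\|\phi_n-\phi\|_{\dha}^2+o(1).
\end{equation}
Second, for $\phi,\psi\in B(u_0,2\eps)$,
\begin{equation}\label{V}
|f(\phi)-f(\psi)|\le(V+C(u_0))|\phi-\psi|\quad\text{with }\|V\|_{3/2}\lsm\eps^4.
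\end{equation}
The Strichartz estimate for $\la$ bounds a solution in $L^\infty L^2\cap L^2L^6$ by its data in $L^2$ and its source in $L^1L^2+L^2L^{6/5}$; see \cite{BPST}, and \cite{BM} for the double endpoint. Let $u,\tilde u$ be weakly continuous solutions with values in $B(u_0,2\eps)$. Their increments in time lie in $\dot H^1\cap\dot H^{-1}\subset L^2$. So on short intervals \eqref{V} gives
\begin{equation}\label{diff}
\|u-\tilde u\|_{L^\infty L^2\cap L^2L^6}\lsm\|u(t_0)-\tilde u(t_0)\|_2.
\end{equation}
This proves uniqueness.

For $0<\sigma\le1$, the equation $iu_t=(1+\sigma\la)^{-1}(\la u-f(u))$ is an ODE in $\dot H^1$ which conserves $E$. We claim that there are $r,T>0$ such that, for all $\sigma\in[0,1]$, continuous energy conserving solutions starting in $B(u_0,r)$ stay in $B(u_0,\eps)$ for $|t|\le T$. Otherwise there are solutions with $u_n(0)\to u_0$ and first exit times $t_n\to0$. Until then $\pa_tu_n$ is bounded in $\dot H^{-1}$, so $u_n(t_n)\rightharpoonup u_0$. As $E(u_n(t_n))\to E(u_0)$, this contradicts \eqref{BL}.

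Let $\sigma\to0$ with fixed data in $B(u_0,r)$. A subsequence converges weakly at each time to a weakly continuous solution $u$ with values in $B(u_0,\eps)$. By \eqref{BL}, $E(u(t))\le E(u(0))$. The construction can be restarted at any time, and by uniqueness it reproduces $u$. So $E(u(t))$ has a local maximum at every $t$. It is also lower semicontinuous by \eqref{BL}. The set where it attains its minimum is then nonempty, open and closed, so it is constant. Now \eqref{BL} shows that $u$ is strongly continuous.

If data converge in $B(u_0,r)$ and $t_n\to t$, then $u_n(t_n)\rightharpoonup u(t)$ by compactness and uniqueness. The convergence is strong by \eqref{BL}. Covering a compact orbit by finitely many such balls gives continuous dependence on $J$. The statement on $T^*$ holds because $T$ is uniform on $B(u_0,r)$.

Finally let $u_0\in C_c^\infty(\R^3\setminus\{0\})$, so that $\la u_0-f(u_0)\in L^2$. The Strichartz estimate for $u-u_0$ and \eqref{V} give $\|u(\tau)-u_0\|_2\lsm|\tau|$. Iterating \eqref{diff}, we see that $k=u(t+\tau)-u(t)$ obeys $\|k\|_2\lsm|\tau|$ on $J$. Thus $u_t\in L^\infty(J;L^2)$. Pairing the equation for $k$ with $k$ and using \eqref{V} locally in time, we get $\|k\|_{\dha}^2\lsm\|u_t\|_{L^\infty L^2}\|k\|_2+\|k\|_2^2\lsm|\tau|$.
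\end{proof}

\begin{lemma}[Regularity of the nonradial part]\label{lem:ell}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $u$ be a solution on a compact interval $J$ with $u_t\in L^\infty L^2(\R^3)$, $\|p\|_\infty\le2$ and $\|h\|_{H^1}\le\delta_0$. Then $e^{-y}h\in L^\infty(J;H^2)$. In particular $\|h\|_{X(J)}<\infty$.
\end{lemma}

\begin{proof}
On mean-free functions, $(-\Delta+\nu^2)^{-1}$ maps $H^{-1}$ to $H^1$ and $e^yL^2$ to $e^yH^2$ with absolute bounds, as in Lemma \ref{lem:comm}. Since $p\in C(J;H^1)$, there is $R$ with $|p|\le\delta_0$ for $y<-R$ and $t\in J$. Fix $t$, and write $N(k)=f(p+k)-f(p)-f'(p)k$. By \eqref{sys}, $h$ is a fixed point of
\[
\Phi(k)=(-\Delta+\nu^2)^{-1}\bigl[1_{y<-R}f'(p)k+(1-\Pi)N(k)+F\bigr],\qquad F=1_{y\ge-R}f'(p)h+ie^{2y}h_t.
\]
Here $F\in H^{-1}$, and $\|e^{-y}F\|_2$ is bounded on $J$. For small $\delta_0$, the map $\Phi$ has Lipschitz constant at most $\frac12$ on the mean-free $k$ with $\|k\|_{H^1}\le2\delta_0$. For such $k$, the inequality $\|\phi\|_{10}^5\lsm\|\phi\|_{\dot H^1}^4\|\phi\|_{\dot H^2}$ on $\R^3$ gives
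\[
\|e^{-y}N(k)\|_2\lsm\|k\|_3\|e^{-y}k\|_6+\|e^{-y}|k|^5\|_2\lsm\delta_0\|e^{-y}k\|_{H^2}.
\]
Hence $\|e^{-y}\Phi(k)\|_{H^2}\le\frac12\|e^{-y}k\|_{H^2}+C\|e^{-y}F\|_2$. The iterates $\Phi^n(0)$ stay within distance $\delta_0$ of $h$ and converge to $h$ in $H^1$. Therefore $\|e^{-y}h\|_{H^2}\le2C\|e^{-y}F\|_2$.
\end{proof}

\end{document}
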